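\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\g}{\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bo}{\mathbf 1}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\begin{document}

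\title{Zaremba multiplicities below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $A$, we prove the conjectured asymptotic formula for the number of fractions with denominator $n$ and partial quotients at most $A$, for all but $O(N^{1/2-\kappa})$ integers $n\le N$. In particular it holds for almost all squares, which thin semigroups of dimension arbitrarily close to $1$ can miss entirely.
\end{abstract}
\maketitle
\tableofcontents

\section{Statements}

In this paper we count fractions of bounded type with a given denominator, and show that the expected formula has fewer exceptions than there are perfect squares. Fix $A\ge2$. Let $R(n)$ be the number of reduced fractions $b/n=[a_1,\dots,a_k]$ with $1\le a_i\le A$ and $a_k\ge2$, and let $\delta$ be the Hausdorff dimension of the set of irrationals with partial quotients at most $A$. By Hensley \cite{Hen90,Hen92}, $\sum_{n\le N}R(n)\sim\mathfrak cN^{2\delta}/2\delta$ for some $\mathfrak c=\mathfrak c(A)>0$, and $\delta\to1$ as $A\to\infty$. The quantitative form of Zaremba's conjecture predicts that
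\[
R(n)\ \sim\ \fM(n)\ :=\ \mathfrak c\,\zeta(2)\,\varphi(n)\,n^{2\delta-2};
\]
see \cite[Conjecture 1.7]{BK14} for the order of magnitude and \cite{Hen94,Coh16} for the arithmetic factor.

\begin{thm}\label{thm:1}
There are absolute constants $\kappa>0$ and $A_0$ with the following property. For every $A\ge A_0$ there is an $\eta>0$ such that
\begin{equation}\label{eq:asym}
|R(n)-\fM(n)|\ \le\ n^{-\eta}\,\fM(n)
\end{equation}
for all but $O_A(N^{1/2-\kappa})$ integers $n\le N$.
\end{thm}

Bourgain and Kontorovich \cite{BK14} proved that $R(n)>0$ on a set of density one for $A=50$, and Huang \cite{Hua15} lowered this to $A=5$. Thermodynamic expansion to arbitrary moduli \cite{BKM15,MOW19} reduces their exceptional set to $O(N^{1-\vep})$ for a small $\vep$; see \cite[Remark 8.8]{BK14}. Recent preprints of Shkredov \cite{Shk26} and Zhang \cite{Zha26} announce that $R(n)>0$ for all $n>1$ when $A$ is large. For a class of $n$ containing the primes, Shkredov obtains $n^{2\delta-1-o(1)}$ numerators with partial quotients at most $100A$, and asks for the true order of magnitude. Neither paper gives an asymptotic formula, and we do not use them.

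The exponent $1/2$ is a real barrier. Rickards and Stange \cite{RS24} construct finitely generated subsemigroups of $\SL_2(\Z)$, of dimension arbitrarily close to $1$, with orbits that contain no squares although no congruence forbids them. So no argument that uses only large dimension and congruence equidistribution can go below $N^{1/2}$. Theorem \ref{thm:1} shows that large full alphabets have no such reciprocity obstruction, even at the level of multiplicities.

\begin{cor}\label{cor:1}
Let $A\ge A_0$, and let $f\in\Z[x]$ be quadratic with positive leading coefficient. Then \eqref{eq:asym} holds at $n=f(k)$ for all but $O_{A,f}(K^{1-2\kappa})$ integers $1\le k\le K$. In particular it holds for almost all squares, and for almost all squares of primes.
\end{cor}

This is immediate from Theorem \ref{thm:1}. We do not prove \eqref{eq:asym} for every large $n$, and we do not compute $\kappa$ or $A_0$.

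\section{Proofs}

We test $R$ against a sparse set by Linnik's dispersion method. This trades the sparse set of denominators $n\asymp N$ for the full set of determinants $d$ slightly above $N^{1/2}$, but twists the fractions $a/d$ by an unknown Dirichlet character modulo $d$. For the semigroups of \cite{RS24}, the Jacobi symbol is a character for which such sums do not cancel. We show that for $\{1,\dots,A\}$ they do cancel, using the criterion of Daboussi and K\'atai \cite{Kat86,BSZ13}. For this we must count, in residue classes to arbitrary moduli, the rationals $y$ for which both $y$ and a rational M\"obius image of $y$ have bounded partial quotients. We treat both conditions as small holes in the Gauss map, whose expansion comes from Selberg's theorem.

The congruence transfer operators are in the tradition of \cite{BGS11,BKM15,MOW19}, with stopping times as in \cite{BD17} and Dolgopyat's mechanism \cite{Dol98} at high frequency. Reading one continued fraction from another with finite memory goes back to Raney \cite{Ran73}. The minor arc argument in \S\ref{sec:char} is modeled on \cite{BK14}.

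Theorem \ref{thm:1} will be deduced from the following estimate, whose exponents do not depend on $A$.

\begin{thm}\label{thm:main}
For every sufficiently small $\kappa>0$ there is a $\kappa'>0$ such that the following holds for all large $A$. Let $L=\lfloor N^{1/2-\kappa}\rfloor$. Let $\alpha$ be a real sequence supported in $[N/2,3N]$, with $|\alpha|\le1$, $\sum|\alpha(n)|\ll L$, and
\begin{equation}\label{eq:bal}
\sum_n\alpha(n)\frac{\varphi(n)}n\,e(\tau n/N)\ \ll\ (1+|\tau|)LN^{-\kappa}\qquad(\tau\in\R).
\end{equation}
Then $\sum_n\alpha(n)R(n)\ll_A LN^{1-\kappa'}$.
\end{thm}

\subsection{Notation}

Throughout, $A$ exceeds a large absolute constant, and $c,C$ are positive absolute constants that may change from line to line. In \S\ref{sec:two} and in the proofs of Lemma \ref{lem:sel} and Proposition \ref{prop:gap}, implied constants are absolute unless indicated. Elsewhere they may depend on $A$ and $\vep$. For the large sieve and Gauss sums we refer to \cite{IK04}.

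For a word $w=(a_1,\dots,a_k)$ of positive integers, put
\[
\g_w=\prod_{i=1}^k\begin{pmatrix}0&1\\1&a_i\end{pmatrix}=\begin{pmatrix}p'_w&p_w\\q'_w&q_w\end{pmatrix},
\qquad y_w=\frac{p_w}{q_w},\qquad \xi_w=\frac{q'_w}{q_w}.
\]
The matrices of nonempty words are exactly the elements of $\GL_2(\Z)$ with $0\le p'\le\min(p,q')$ and $\max(p,q')\le q$. Matrices act on column vectors $s=(p,q)^t$ and on their slopes $y(s)=p/q$. The interval $I_w=\g_w[0,1]$ has length $\asymp q_w^{-2}$, and $q_{uw}\asymp q_uq_w$. For $x\in[0,1]$ write
\[
(x,1)\g_w=j_w(x)\,(x_w,1).
\]
Then $j_w(x)=q_w+xp_w$, $|dx_w/dx|\le q_w^{-2}$, and $x_w=\xi_w+O(q_w^{-2})$.

Call $w$ \emph{bounded} if all its digits are at most $A$. Let $\cZ$ be the set of vectors $(p_w,q_w)^t$ with $w$ bounded and with last digit at least $2$, so that $R(n)=\#\{s\in\cZ:q(s)=n\}$. The set $\cZ^*$ of their slopes lies in $\cK=[\frac1{A+1},\frac{A+1}{A+2}]$. For rational $y\in(0,1)$,
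\begin{equation}\label{eq:markov}
\g_wy\in\cZ^*\quad\Longleftrightarrow\quad w\text{ is bounded and }y\in\cZ^*.
\end{equation}
We cut words from either end using
\[
\cP_T=\{w\text{ bounded}:q'_w<T\le q_w\},\qquad \cS_S=\{s\in\cZ:p(s)<S\le q(s)\}.
\]
The intervals $I_w$, $w\in\cP_T$, have disjoint interiors, and $q_w\le(A+1)T$. For $S\ge2$, each $s\in\cZ$ with $q(s)\ge S$ is uniquely $\g_us_0$ with $u$ bounded and $s_0\in\cS_S$, and then $q(s_0)\le(A+1)S$.

Let $\Omega_m$ be the set of primitive vectors modulo $m$, let $\pi$ be the permutation representation of $\GL_2(\Z)$ on $\ell^2(\Omega_m)$, and let $[s]$ be the indicator of the class of $s$. By the divisor bound, for every integer $d$,
\begin{equation}\label{eq:div}
\#\{s,s'\in\Z^2:|s|,|s'|\ll Y,\ \det(s,s')=d\}\ \ll\ Y^{2+\vep}.
\end{equation}

\subsection{Two expansions of one number}\label{sec:two}

Let $B$ be an integer matrix with $|\det B|=\Delta\ge1$. Put $C_0=10$, fix a parameter $S\ge A^{C_0}\sqrt\Delta$, and define
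\[
\cZ_B=\{s\in\cZ:B^{-1}y(s)\in\cZ^*\},\qquad \cZ_B^+=\{s\in\cZ_B:q(s)\ge S\}.
\]
For $w$ bounded and $s\in\cZ$, we have $\g_ws\in\cZ_B$ if and only if $s\in\cZ_{\g_w^{-1}B}$. Call $B$ \emph{admissible} if $B^{-1}[0,1]\subset[0,1]$. In that case $\g_w^{-1}B$ is admissible too.

Let $\Lambda\subset\Z^2$ be a lattice. A \emph{marker} for $(\Lambda,w)$ is a matrix $G=G_0\g_{(a,a')}$ such that $G_0\Z^2=\Lambda$, $G_0[0,1]\subset[0,1]$, and $I_w\subset G[0,1]$. Whenever there is one, we fix a choice $G(\Lambda,w)$. Note that $\g_w^{-1}G$ is admissible. The next lemma says that a long block makes the second expansion forget everything about $B$ except the lattice $B\Z^2$.

\begin{lem}\label{lem:mark}
Let $w$ be bounded and $\Lambda=B\Z^2$.
\begin{enumerate}
\item[(i)] If $q_w\ge A^{C_0}\|B\|$, then $\g_w^{-1}B$ is admissible or $\cZ_{\g_w^{-1}B}$ is empty.
\item[(ii)] If $B$ is admissible and $G$ is a marker for $(\Lambda,w)$, then $G=\pm B\g_v$ for a word $v$. The set $\cZ_{\g_w^{-1}B}$ equals $\cZ_{\g_w^{-1}G}$ if $v$ is bounded, and is empty otherwise.
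\item[(iii)] If $B$ is admissible, $q_w\ge A^{C_0}$, and $\cZ^+_{\g_w^{-1}B}$ is nonempty, then $(\Lambda,w)$ has a marker.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The arc $B^{-1}I_w$ has chordal diameter $\ll\|B\|^2q_w^{-2}$. If it meets $\cK$, it therefore lies in $[0,1]$.

(ii) The matrix $B^{-1}G_0\in\GL_2(\Z)$ maps $[0,1]$ into itself, and $\g_a$ maps $[0,\infty]$ into $[0,1]$. So, up to sign, $B^{-1}G_0\g_a$ has nonnegative entries and its bottom row dominates its top row. After multiplication by $\g_{a'}$ the second column also dominates the first, so $B^{-1}G=\pm\g_v$. The second claim follows from \eqref{eq:markov}.

(iii) Take $s\in\cZ^+_{\g_w^{-1}B}$, and let $y=B^{-1}\g_wy(s)\in\cZ^*$ have denominator $q^*$. Put $I^*=B^{-1}[0,1]$, $J^*=B^{-1}I_w$, and $\varrho=\operatorname{dist}(y,\partial I^*)$. Since $I_w\subset\cK$, the M\"obius invariance of the Hilbert metric on an interval gives
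\[
|J^*|\ \ll\ Aq_w^{-2}\varrho.
\]
The integer matrix $\Delta B^{-1}\g_w$ has determinant $\pm\Delta$ and maps $[0,1]$ onto $J^*$. Its bottom row gives a linear function $j$ of constant sign on $[0,1]$, and $|J^*|=\Delta/|j(0)j(1)|$. Also $q^*\ge|j(y(s))|\,q(s)/\Delta$ with $y(s)\in\cK$. Hence
\[
(q^*)^2|J^*|\ \gg\ A^{-2}S^2/\Delta\ \ge\ A^{2C_0-2}.
\]
Let $[0,1]=I_{v_0}\supset\dots\supset I_{v_k}$ correspond to the prefixes of the expansion of $y$. Consecutive lengths have ratio $\gg A^{-2}$, and $|I_{v_k}|\asymp(q^*)^{-2}$. Let $i$ be least with $|I_{v_i}|<\varrho$. Then $I_{v_i}\subset I^*$ and $|I_{v_i}|\gg A^{-2}\varrho$, and the two displays give $k\ge i+3$. So the distance from $y$ to $\partial I_{v_{i+2}}$ is $\gg A^{-7}\varrho$, which exceeds $|J^*|$. Thus $G_0=B\g_{v_i}$ and $G=B\g_{v_{i+2}}$ define a marker.
\end{proof}

\subsection{Expansion with holes}

We use Selberg's theorem in the following standard form.

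\begin{lem}\label{lem:sel}
Let $\sigma$ be a finite-dimensional unitary representation of a congruence quotient of $\GL_2(\Z)$, with no nonzero $\SL_2(\Z)$-fixed vector. If $f$ is $1$-Lipschitz and supported in the unit ball of $M_2(\R)$, then
\[
\Big\|\sum_{\g\in\GL_2(\Z)}f(\g/T)\sigma(\g)\Big\|\ \ll\ T^{2-c}.
\]
\end{lem}

\begin{proof}
It suffices to treat the sum over $\SL_2(\Z)$. By the bound $\lambda_1\ge3/16$ of \cite{Sel65}, matrix coefficients of the representation of $\SL_2(\R)$ induced from $\sigma$ are $O(\|g\|^{-1/3})$ times Sobolev norms of fixed order, uniformly in the level. Let $\psi$ be a smooth bump of mass one on the $\vartheta$-neighborhood of the identity. For a unit vector $\xi$ put $F_\xi(g)=\sum_\g\psi(\g g)\sigma(\g)^{-1}\xi$. Then
\[
\int f(g/T)\langle gF_\xi,F_{\xi'}\rangle\,dg\ \ll\ \vartheta^{-C}T^{5/3}.
\]
By unfolding, the integral is $\sum_\g(f(\g/T)+O(\vartheta))\langle\sigma(\g)\xi,\xi'\rangle$, summed over the $O(T^2)$ elements of norm $O(T)$. Take $\vartheta$ to be a small power of $1/T$.
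\end{proof}

Let $V\subset\ell^2(\Omega_m)$ be an invariant subspace, with orthogonal projection $\Pi$. For admissible $B$ with $|\det B|=\Delta$ and for $x\in[0,1]$, put
\[
\cD(B,x)=\sum_{s\in\cZ_B^+}(q(s)+xp(s))^{-z}\,\Pi[s],\qquad
\Theta=\max_{|c_s|\le1}\Big\|\sum_{s\in\cS_S}c_s\Pi[s]\Big\|.
\]

\begin{prop}\label{prop:gap}
There are absolute constants $c_0,C_1>0$ such that $\cD(B,x)$ continues holomorphically to the region $2-c_0\le\Re z\le3$, $|\Im z|\ge A^{C_1}$, where
\[
\|\cD(B,x)\|\ \ll_A\ \Delta\,|z|^CS^{-\Re z}\,\Theta.
\]
Suppose that, for each lattice of index $\Delta$, its stabilizer in $\SL_2(\Z)$ fixes no nonzero vector of $V$. Then the same holds with no restriction on $\Im z$.
\end{prop}

\begin{proof}
Put $b=2+|\Im z|$. Consider $V$-valued functions $F(B,x)$, with $B$ admissible and $|\det B|=\Delta$, that are $C^1$ in $x$, depend on $B$ only through the set $\cZ_B^+$, and vanish when this set is empty. Give them the norm
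\[
\|F\|^2=\sum_{\Lambda}\ \sup_{B\Z^2=\Lambda,\ x}\big(\|F(B,x)\|+b^{-1}\|\partial_xF(B,x)\|\big)^2,
\]
where $\Lambda$ runs over lattices of index $\Delta$. This class is preserved by
\[
\cL_TF(B,x)=\sum_{w\in\cP_T}j_w(x)^{-z}\pi(\g_w)F(\g_w^{-1}B,x_w).
\]
Since $|j_w^{-z}|\ll(AT)^{c_0}|I_w|$, we have $\|\cL_T\|\ll(AT)^{c_0}$. We claim that $\cL=\cL_T\cL_{T'}\cL_T$ has norm at most $1/2$ in each of two cases:
\begin{enumerate}
\item[(a)] $b\ge A^{C_1}$, $T\asymp b$, and $T'=A^{C_0}$;
\item[(b)] $b\le3A^{C_1}$, $T=T'=A^{C_2}$, and $V$ has no fixed vectors as above.
\end{enumerate}
We assume $c_0\le1/100$. The constants are chosen in the order $C_1$, $C_2$, $c_0$.

The claim implies the proposition. Indeed, write $s=\g_us_0$ with $s_0\in\cS_S$, and remove triples of blocks from the left of $u$ for as long as possible. For $\Re z>2$ this gives $\cD=\sum_{k\ge0}\cL^k\cD_0$, where $\cD_0$ is the part of $\cD$ in which $u$ contains no full triple. There are $O_A(b^C)$ such $u$ and at most $\Delta^2$ lattices, so $\|\cD_0\|\ll_A\Delta b^CS^{-\Re z}\Theta$. Each $\cL^k\cD_0$ is entire in $z$. Taking $T$ constant on overlapping horizontal strips, we obtain the continuation and the bound.

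To prove the claim, put $F_1=\cL_{T'}\cL_TF$, and let $\cN$ be the $\ell^2$ norm over $\Lambda$ of
\[
\sup_{B\Z^2=\Lambda}\ \sum_{w_1\in\cP_T}|I_{w_1}|\,\|F_1(\g_{w_1}^{-1}B,\xi_{w_1})\|.
\]
Since $x_{w_1}-\xi_{w_1}$ and its derivative are $O(T^{-2})$,
\begin{equation}\label{eq:N}
\|\cL F\|\ \ll\ (AT)^{c_0}\cN+(AT)^{3c_0}bT^{-2}\|F\|.
\end{equation}
Below, an expression involving a marker that does not exist is read as zero.

\smallskip
\emph{Case} (a). For $w_2\in\cP_{T'}$, let $\mathbf F_{w_2}(x)$ be the function
\[
\Lambda\mapsto\cL_TF(\g_{w_2}^{-1}G(\Lambda,w_2),x),
\]
with its $\ell^2$ norm. Lemma \ref{lem:mark}, applied to the middle block, gives
\[
\cN\ \ll\ A^C\max_{w_2}\sum_{w_1\in\cP_T}|I_{w_1}|\,\|\mathbf F_{w_2}((\xi_{w_1})_{w_2})\|.
\]
Replacing $x_{w_3}$ by $\xi_{w_3}$, we have
\[
\mathbf F_{w_2}(x)=\sum_{w_3\in\cP_T}q_{w_3}^{-z}(1+xy_{w_3})^{-z}\mathbf f_{w_3}+O\big((AT)^{c_0}bT^{-2}\|F\|\big),
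\]
where the $\mathbf f_{w_3}$ are independent of $x$ and have norm at most $\|F\|$. Integration by parts gives
\[
\int_0^1(1+xy)^{-z}(1+xy')^{-\bar z}\,dx\ \ll\ \min\big(1,(b|y-y'|)^{-1}\big).
\]
The points $y_{w_3}$ lie in the essentially disjoint intervals $I_{w_3}$, of length $\ll1/b$. Therefore
\[
\int_0^1\|\mathbf F_{w_2}(x)\|^2\,dx\ \ll\ (AT)^{2c_0}b^{-1}(\log b)\|F\|^2.
\]
Each value $(\xi_{w_1})_{w_2}$ occurs at most twice, distinct values are $A^{-C}T^{-2}$ apart, and $|I_{w_1}|\le T^{-2}$. Also $\|\partial_x\mathbf F_{w_2}\|\ll b(AT)^{c_0}\|F\|$. Comparing the sum over $w_1$ with an integral, we get $\cN\ll A^C(AT)^{c_0}b^{-1/3}\|F\|$. By \eqref{eq:N}, the claim holds if $C_1$ is large.

\smallskip
\emph{Case} (b). Write $G_1=G(\Lambda,w_1)$ and $\Lambda_2=\g_{w_1w_2}^{-1}\Lambda$, and put
\[
\mathbf f_{w_3}(\Lambda_2)=\pi(\g_{w_3})F(\g_{w_3}^{-1}G(\Lambda_2,w_3),\xi_{w_3}).
\]
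By Lemma \ref{lem:mark}, $F_1(\g_{w_1}^{-1}B,\xi_{w_1})$ is either zero or equal to $F_1(\g_{w_1}^{-1}G_1,\xi_{w_1})$. By the same lemma, the latter is
\begin{equation}\label{eq:mid}
\sum_{w_2,w_3\in\cP_T}\iota(\Lambda,w_1,w_2,w_3)\,j_{w_2w_3}(\xi_{w_1})^{-z}\pi(\g_{w_2})\mathbf f_{w_3}(\Lambda_2),
\end{equation}
up to an error that is absorbed by the last term of \eqref{eq:N}. Here $\iota=0$ if both markers exist and the word $v$ defined by $\g_{w_1w_2}G(\Lambda_2,w_3)=\pm G_1\g_v$ is not bounded, and $\iota=1$ otherwise.

We compare \eqref{eq:mid} with a smooth sum. Choose $0\le\varpi\le1$ on $M_2(\R)$, with Lipschitz constant $\ll A^C/T$, that equals $1$ where
\begin{gather*}
p/q,\ q'/q\in\cK,\qquad q'\le T-T/A,\\
T+T/A\le q\le(A+1)T,\qquad 0\le p'\le q,
\end{gather*}
and is supported where
\[
\tfrac1{2A}\le p/q,\ q'/q\le1-\tfrac1{2A},\qquad q'<T<q<2AT,\qquad |p'|\le2q.
\]
Every element of $\GL_2(\Z)$ in the support is the matrix of a word.

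First replace $\iota\,\bo_{\cP_T}(w_2)$ in \eqref{eq:mid} by $\varpi(\g_{w_2})$, letting $w_2$ run over all words. For fixed $w_1$ and $w_3$, the function $j_{w_2w_3}(\xi_{w_1})$ is linear in $\g_{w_2}$ and is at least $Tq_{w_3}$. So Lemma \ref{lem:sel} applies to the representation
\[
(\sigma(\g)\mathbf f)(\Lambda)=\pi(\g)\mathbf f(\g^{-1}\Lambda),
\]
which has no fixed vectors by hypothesis. The smooth sum thus contributes $\ll A^Cb(AT)^{2c_0}T^{-c}\|F\|$ to $\cN$.

To control the difference, we show that for each $\Lambda$ with an admissible basis $B_0$,
\begin{equation}\label{eq:holes}
\sum_{w_1,w_3\in\cP_T}\sum_{w_2}|I_{w_1}||I_{w_2}||I_{w_3}|\,\big|\varpi(\g_{w_2})-\iota\,\bo_{\cP_T}(w_2)\big|\ \ll\ \frac{\log T}A.
\end{equation}
The functions $\varpi$ and $\bo_{\cP_T}$ differ only on words with $q'<T\le q$ that have a digit above $A$, or have $q'$ or $q$ within $T/A$ of $T$. Words of the first kind have total length $\ll(\log T)/A$. This is because a point lies in $O(\log T)$ intervals $I_u$ with $q_u<T$, and in each of them the next digit exceeds $A$ on a proportion $\ll1/A$. Words of the second kind have total length $\ll1/A$, by counting pairs $(q',q)$.

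If $\iota=0$, then $I_{w_1w_2w_3}\subset G_*[0,\frac1{A+1}]$, where $G_*=G_1\g_{v'}$ for a prefix $v'$ of $v$. By Lemma \ref{lem:mark}(ii), every such $G_*$ has the form $\pm B_0\g_{v''}$. So the intervals $G_*[0,1]$ are nested or have disjoint interiors. Moreover $G_*=G_0\g_{(a,a')}\g_{v'}$, where $G_0$ has no pole on $[0,1]$. So the bottom row of $\pm G_*$ satisfies $0\le q'\le q$, and the derivative of $G_*$ varies by a factor at most $4$ on $[0,1]$. Hence $G_*[0,\frac1{A+1}]$ has relative length $\ll1/A$ in $G_*[0,1]$, and a point lies in $O(\log T)$ of the intervals $G_*[0,1]$ of length $\gg(AT)^{-6}$. This proves \eqref{eq:holes}.

By \eqref{eq:holes} and Cauchy--Schwarz over $(w_1,w_2,w_3)$, the difference contributes $\ll(AT)^{2c_0}((\log T)/A)^{1/2}\|F\|$ to $\cN$. Altogether
\[
\|\cL\|\ \ll\ (AT)^{3c_0}\Big(A^CbT^{-c}+\Big(\frac{\log T}A\Big)^{1/2}\Big).
\]
This is at most $1/2$ if $C_2$ is large, $c_0$ is small in terms of $C_2$, and $A$ is large.
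\end{proof}

Call a function $\Psi$ on $\R^2$ \emph{$W$-smooth} if it is supported in a fixed compact subset of the half-plane $q>0$, and its derivatives of each order $j\ge0$ are $O_j(W^j)$.

\begin{cor}\label{cor:equi}
There is an absolute $c_2>0$ such that the following hold for $W$-smooth $\Psi$.
\begin{enumerate}
\item[(a)] Let $m\le Y^2$ and let $\chi$ be a character modulo $m$. Let $\Pi$ project onto the functions of mean zero on $\Omega_m$ that transform by $\chi$ under scalars. Then
\[
\Big\|\Pi\sum_{s\in\cZ}\Psi(s/Y)[s]\Big\|^2\ \ll\ W^C\frac{Y^{4+\vep}}{m\varphi(m)}\Big(\frac{Y^2}m\Big)^{-c_2}.
\]
\item[(b)] Let $\|B\|\le W$, with $\Delta=|\det B|$ square-free and dividing $m$. Let $\Pi$ project onto the functions whose sum over each fiber of $\Omega_m\to\mathbb P^1(\Z/\Delta\Z)$ is zero. Then
\[
\Big\|\Pi\sum_{s\in\cZ_B}\Psi(s/Y)[s]\Big\|\ \ll\ W^CY^{2-c_2}.
\]
\end{enumerate}
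\end{cor}

\begin{proof}
In (a), take $B=I$. In both parts $V$ has no fixed vectors, since the orbits on $\Omega_m$ of the stabilizer of a lattice of square-free index $\Delta$ are unions of fibers.

Write $s=\g_us_1$ with $u\in\cP_U$. Then $y(s)=y_u+O(U^{-2})$ and $q(s)=q_u(q(s_1)+\xi_up(s_1))$. Replacing the slope of $s$ by $y_u$ changes $\Psi(s/Y)$ by $O(WU^{-2})$ and leaves a smooth function $\Psi_u(q(s)/Y)$. If $Y/U$ is a large multiple of $S$, Mellin inversion turns the resulting sum into
\begin{equation}\label{eq:mellin}
\sum_u\frac{\pi(\g_u)}{2\pi i}\int\widetilde\Psi_u(z)\Big(\frac Y{q_u}\Big)^z\cD(\g_u^{-1}B,\xi_u)\,dz
\ \ll\ W^CY^2\Big(\frac Y{US}\Big)^{-c_0}\frac\Theta{S^2},
\end{equation}
on moving to $\Re z=2-c_0$, provided that each $\g_u^{-1}B$ that contributes is admissible.

For (b) we may assume $W\le Y^{1/10}$. Take $U=Y^{1/2}$ and $S=A^{C_0}\sqrt\Delta$. Then Lemma \ref{lem:mark}(i) gives admissibility, and $\Theta\ll S^2$.

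For (a), note that for any coefficients $c_s$,
\[
\Big\|\Pi\sum_sc_s[s]\Big\|^2\ \le\ \frac1{\varphi(m)}\sum_{m\mid\det(s,s')}|c_sc_{s'}|.
\]
With \eqref{eq:div}, this settles the case of bounded $Z=Y^2/m$. Otherwise take $U=Z^{1/4}$ and $S=A^{C_0}\sqrt m$. The same inequality shows that the squared norm of the error from replacing slopes is $\ll W^2Y^{4+\vep}/(m\varphi(m)Z)$. It also gives $\Theta^2\ll S^2/\varphi(m)$, since each $s\in\cS_S$ has $O(1)$ partners $s'\in\cS_S$ with $m\mid\det(s,s')$. Now apply \eqref{eq:mellin}.
\end{proof}

\subsection{Character sums over numerators}\label{sec:char}

For primitive $s,s'$ with $m\mid\det(s,s')$, define the unit $a(s,s')$ modulo $m$ by $s'\equiv as$. Pairs with determinant $d\ne0$ and a given $a$ modulo $d$ form one $\SL_2(\Z)$-orbit. Let $D=Y^2$, and let $g_i(s)=\bo_\cZ(s)\Psi_i(s/Y)$ for $i=1,2$, with $\Psi_i$ being $P$-smooth. We extend $g_i$ by zero to $\R^2$, and put
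\[
F_d(a)=\sum_{\substack{\det(s,s')=d\\a(s,s')=a}}g_1(s)g_2(s'),\qquad K(d,\chi)=\sumst_{a\ (d)}F_d(a)\chi(a).
\]
Two pairs in this sum differ by a matrix of norm $\ll D/|d|$, so
\begin{equation}\label{eq:Fd}
F_d(a)\ \ll\ (D/|d|)^4.
\end{equation}
Let $K^*(d)$ be the maximum of $|K(d,\chi)|$ over characters modulo $d$ of conductor at least $D^{1/100}$, or zero if there are none.

\begin{prop}\label{prop:char}
There is an absolute $c_1\in(0,1/10)$ such that, if $P\le D^{c_1}$, then
\[
\sum_{|d|\ge D/P}K^*(d)\ \ll\ D^{2-c_1}.
\]
\end{prop}

\begin{proof}
Let $Q$ be a small fixed power of $D$, let $H$ be a small fixed power of $Q$, and take $c_1$ so small that $P$ is at most a small power of $H$. All these exponents are absolute. Let $\chi_d$ attain the maximum $K^*(d)$. We set $\chi_d=0$ unless $D/P\le|d|\ll D$ and such a character exists.

\smallskip
\emph{Step 1: dilating the numerator.} Let $\cH$ be the set of primes in $[H,2H]$. Only $O(1)$ of them divide $d$, and for the others $K(d,\chi_d)=\chi_d(h)\sum_a\chi_d(a)F_d(ha)$. Averaging over $h$ and using Cauchy--Schwarz in $a$, we find
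\begin{equation}\label{eq:katai}
\sum_{|d|\ge D/P}K^*(d)^2\ \ll\ \frac{D^3P^8}{|\cH|}+\frac D{|\cH|^2}\sum_{h\ne h'}\Big|\sum_d\chi_d(h)\overline{\chi_d(h')}\,\cC(d)\Big|,
\end{equation}
where $\cC(d)=\cC_{h,h'}(d)=\sum_aF_d(ah/h')\overline{F_d(a)}$.

Let $(d,hh')=1$, and let $(s,s')$ have invariants $(d,a)$. The pairs with invariants $(d,ah/h')$ are exactly the primitive integer pairs $(h'B^{-1}s,\,hB^{-1}s')$ with $B$ integral of determinant $hh'$. Indeed, $B$ is determined by the two pairs. It is integral at primes not dividing $d$ because the new pair is a basis there, and at primes dividing $d$ because the invariants match. For $|d|\ge D/P$, only matrices with $\|B\|\ll HP$ contribute. Thus
\begin{equation}\label{eq:C}
\cC(d)=\sum_{\substack{\det B=hh'\\ \|B\|\ll HP}}\ \sum_{\det(s,s')=d}f_1(s)f_2(s'),
\end{equation}
where $f_1(s)=\overline{g_1(s)}g_1(h'B^{-1}s)$ and $f_2(s')=\overline{g_2(s')}g_2(hB^{-1}s')$. We take \eqref{eq:C} as the definition of $\cC(d)$ for all $d$. With $\Lambda=B\Z^2$,
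\begin{equation}\label{eq:f1}
f_1(s)=\bo_{\cZ_B}(s)\cdot\bo\{s\in\Lambda+h\Z^2,\ s\notin\Lambda+h'\Z^2\}\cdot\Psi(s/Y),
\end{equation}
where $\Psi$ is $P^2$-smooth. The function $f_2$ has the same form with $h$ and $h'$ exchanged. In particular, only pairs with $\det(s,s')$ coprime to $hh'$ contribute to \eqref{eq:C}. By \eqref{eq:Fd}, $\cC(d)\ll DP^8$ for $|d|\ge D/2P$. Put $\widehat\cC(\theta)=\sum_d\cC(d)e(d\theta)$.

\smallskip
\emph{Step 2: minor arcs.} Let $\mathfrak m$ be the set of $\theta\in\R/\Z$ with $\|j\theta\|>Q/D$ for all $1\le j\le Q$. We show that
\begin{equation}\label{eq:minor}
\|\widehat\cC\|_{L^2(\mathfrak m)}\ \ll\ D^{3/2}H^CQ^{-1/9}.
\end{equation}
Fix $B$. Let $S$ be a small constant multiple of $Q^{1/2}$, and write $s=\g_us_0$ with $s_0\in\cS_S$ and $q_u\asymp U=Y/S$. Write $u=u'w$, where $w$ is the shortest suffix with $q_w\ge A^{C_0}$. By Lemma \ref{lem:mark}, the set $\cS_S\cap\cZ_{\g_u^{-1}B}$ is either empty or determined by $w$ and the lattice $\g_{u'}^{-1}\Lambda$. We discard the $u$ for which it is empty. We sort the others into $O(H^C)$ classes according to $w$, this lattice, and $\g_u$ modulo $hh'$. In each class, the first two factors of \eqref{eq:f1} depend only on $s_0$.

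Next sort the $s_0$ into $O(S^{1/2})$ cells of diameter $S^{3/4}$. In the third factor of \eqref{eq:f1}, replace $s_0$ by a fixed point of its cell. By \eqref{eq:div} and Parseval, this costs $O(D^{3/2+\vep}P^2S^{-1/4})$ in $L^2$. We are left with $O(H^CS^{1/2})$ sums
\[
\Sigma(\theta)=\sum_{s_0\in\cS_S}b(s_0)\sum_vf(v)\,e(\theta\det(s_0,v)),\qquad |b|\le1.
\]
Here $|f(v)|$ is bounded by a constant times the number of pairs $(u,s')$ with $v=\det(\g_u)\g_u^{-1}s'$, so $f$ is supported in $|v|\ll X_0=UY=D/S$.

For given $v$, the rows of $\g_u$ lie in a symmetric convex region of area $\ll X_0/|v|$. If it contains a basis of $\Z^2$, it contains $O(X_0/|v|)$ lattice points. It then also contains $O(X_0/|v|)$ bases, because the Farey graph is planar. Hence $\sum|f(v)|^2\ll X_0^2\log D$.

Let $\theta,\theta'\in\mathfrak m$ lie in the same coset of $\lceil D\rceil^{-1}\Z$. Suppose that $\theta s_0-\theta's_0'$ is within $\vartheta/X_0$ of some $\lambda\in\Z^2$, where $\vartheta$ is a small constant. Taking the determinant with $s_0'$ gives $\|\theta\det(s_0,s_0')\|\ll S^2/D$. Since $\det(s_0,s_0')\ll S^2$, the definition of $\mathfrak m$ forces $s_0=s_0'$. Then $\det(\lambda,s_0)=0$, so $\lambda\in\Z s_0$ and $\|\theta-\theta'\|\ll\vartheta/D$. Hence $\theta=\theta'$.

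The points $\theta s_0$ are therefore $\gg X_0^{-1}$ apart in $\R^2/\Z^2$. Apply Cauchy--Schwarz in $s_0$ and the two-dimensional large sieve, and integrate over the cosets. This gives
\[
\int_{\mathfrak m}|\Sigma|^2\ \ll\ S^2D^{-1}X_0^2\sum_v|f(v)|^2\ \ll\ D^3S^{-2}\log D.
\]
Summing over classes, cells and $B$ proves \eqref{eq:minor}.

\smallskip
\emph{Step 3: major arcs.} Let $m\le Q$, $(k,m)=1$ and $|\beta|\le2Q/D$. For fixed $B$ and $s'$, apply Corollary \ref{cor:equi}(b) modulo $\operatorname{lcm}(m,hh')$, with the weight $\Psi(s/Y)e(\beta\det(s,s'))$. The middle factor of \eqref{eq:f1} is constant on fibers. So we may replace $e(k\det(s,s')/m)$ by its average over the fiber of $s$.

On that fiber, $\det(s,s')$ is a uniformly distributed unit at the primes $h$ and $h'$. Independently, at the other primes it is distributed like a coordinate of a random primitive vector. Therefore
\begin{equation}\label{eq:major}
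\widehat\cC(k/m+\beta)=r(m)\widehat\cC(\beta)+O(D^{2-c}Q^C).
\end{equation}
Here $r$ is multiplicative and supported on square-free integers, with $r(p)=-1/(p-1)$ for $p=h,h'$ and $r(p)=-1/(p^2-1)$ otherwise.

Let $\omega_0$ be smooth, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Put
\[
\cC^\sharp(d)=\int\omega_0(D\beta/Q)\,\widehat\cC(\beta)e(-d\beta)\,d\beta.
\]
This is $\cC$ smoothed at scale $D/Q$. So for $|d|\ge D/P$ it is $O(DP^8)$, and it varies by $O(DP^8/Q)$ on intervals of length $D/Q^2$. By Parseval, \eqref{eq:minor} and \eqref{eq:major}, the inner sum in \eqref{eq:katai} equals
\[
\sum_d\chi_d(h)\overline{\chi_d(h')}\,\cC^\sharp(d)\sum_{m\le Q}r(m)c_m(d)+O(D^2/H),
\]
where $c_m$ is the Ramanujan sum. For $(d,hh')=1$, the sum over $m$ is $\mathfrak s(d)+O(H^{-1}\log D)$, where $\mathfrak s(d)\ll\log D$ does not depend on $h,h'$. Cutting the range of $d$ into intervals $I$ of length $D/Q^2$, we bound the inner sum in \eqref{eq:katai} by a constant times
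\begin{equation}\label{eq:cells}
DP^8\sum_I\Big|\sum_{d\in I}\mathfrak s(d)\chi_d(h)\overline{\chi_d(h')}\Big|+D^2P^8H^{-1}\log D.
\end{equation}

\smallskip
\emph{Step 4: averaging over $h,h'$.} The mean square over $\cH^2$ of the sum over $d\in I$ is
\begin{equation}\label{eq:ms}
\ll\ (\log D)^2\sum_{d,d'\in I}\Big|\frac1{|\cH|}\sum_{h\in\cH}\chi_d(h)\overline{\chi_{d'}(h)}\Big|^2.
\end{equation}
Fix $d'$, and consider primitive characters $\chi$ of conductor in $[F,2F]$, where $D^{1/100}\le F\ll D$. Let $j=O(1)$ be least with $H^j\ge F^2$. The multiplicative large sieve, applied to $j$th powers, gives
\[
\sum_\chi\Big|\sum_{h\in\cH}\chi(h)\overline{\chi_{d'}(h)}\Big|^{2j}\ \ll\ H^j|\cH|^j.
\]
So the inner sum exceeds $\frac12|\cH|H^{-1/8}$ for $\ll H^{j/4}(\log H)^j\ll F^{3/4}$ characters. Each of them induces $\chi_d$ for $O(D/F)$ values of $d$. Thus the average in \eqref{eq:ms} is at most $H^{-1/8}$ for all but $O(D^{1-1/400})$ values of $d$, and \eqref{eq:ms} is $\ll(\log D)^2|I|^2H^{-1/4}$.

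By \eqref{eq:katai} and \eqref{eq:cells}, $\sum K^*(d)^2\ll D^3P^8H^{-1/8}\log D$. The proposition follows by Cauchy--Schwarz.
\end{proof}

\subsection{Dispersion}

We can now return to the sparse sum.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $b_0=2+4/c_2$, and assume that $\kappa$ is small in terms of $b_0$ and $c_1$. Set
\[
D=Y^2=N^{1/2+b_0\kappa},\qquad X=N/Y,\qquad M=N^{1/2+2\kappa},\qquad P=N^{2\kappa'},
\]
where $\kappa'$ is small in terms of $\kappa$. Write $L_l=\sum_n|\alpha(ln)|$. Then
\begin{equation}\label{eq:Ll}
L_l\ll\min(L,N/l),\qquad \sum_lL_l\ll LN^\vep.
\end{equation}

Cutting off a prefix in $\cP_X$, we have
\[
\sum_n\alpha(n)R(n)=\sum_{u\in\cP_X}\sum_{s\in\cZ}\alpha(v_u\cdot s),\qquad v_u=(q'_u,q_u).
\]
Each $v_u$ is primitive and occurs at most twice, and only $s$ with $q(s)\asymp Y$ contribute. We may therefore insert a weight $\rho(s/Y)$, with $\rho$ real and $1$-smooth. By Cauchy--Schwarz, the sum is $\ll X\cG^{1/2}$, where
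\[
\cG=\sum_{v\text{ primitive}}\omega(v/X)\Big(\sum_{s\in\cZ}\rho(s/Y)\alpha(v\cdot s)\Big)^2
\]
and $\omega\ge0$ is a fixed smooth function of compact support. It suffices to show that
\begin{equation}\label{eq:goal}
\cG\ \ll\ DL^2/P.
\end{equation}
Open the square and put $d=\det(s,s')$.

\smallskip
\emph{Small determinants.} If $d=0$ then $s=s'$. These terms contribute $\ll Y^2(X/Y)L=NL$, which is acceptable.

For $0<|d|\le2D/P$, fix $n=v\cdot s$ and $n'=v\cdot s'$. Using $\SL_2(\Z)$, normalize to $v=(0,1)$, $s=(x,n)^t$ and $s'=(x',n')^t$, with $x$ taken modulo $n$. As $n\asymp XY$, each orbit has $O(1)$ representatives with $|v|\ll X$ and $|s|\ll Y$. There are $O(D/P)$ pairs $(x,x')$ with $0<|xn'-x'n|\le2D/P$. So these terms contribute $\ll DL^2/P$.

\smallskip
\emph{Separation of variables.} Give the remaining terms the smooth weight $1-\omega_0(Pd/D)$, and remove the primitivity of $v$ by M\"obius inversion, writing $v=lv_1$. For fixed $s,s'$, the map $v_1\mapsto(n,n')=(v_1\cdot s,v_1\cdot s')$ is a bijection from $\Z^2$ onto the solutions of $n'\equiv an\pmod d$, where $a=a(s,s')$. We detect this congruence by
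\[
\frac1{|d|}\sum_{m\mid d}\ \sumst_{k\ (m)}e\big(k(n'-an)/m\big).
\]
After multiplication by fixed cutoffs, the weight
\[
\frac D{|d|}\,\big(1-\omega_0(Pd/D)\big)\,\omega(lv_1/X)
\]
is a smooth, compactly supported function $\Phi$ of $(ln/N,\ ln'/N,\ s/Y,\ s'/Y)\in\R^6$. It does not depend on $l$, and its derivatives of order $j$ are $O_j(P^{2j+1})$. We expand $\Phi$ by Fourier inversion. Frequencies above $P^3$ are negligible, and $\int|\widehat\Phi|\ll P^C$.

Fix a frequency. We obtain weights $g_i(s)=\bo_\cZ(s)\Psi_i(s/Y)$ with $P^3$-smooth $\Psi_i$, and sequences $\alpha_i(n)=\alpha(ln)e(\tau_iln/N)$ with $|\tau_i|\le P^3$. With $\widehat\alpha_i(\theta)=\sum_n\alpha_i(n)e(n\theta)$, put
\begin{gather*}
\lambda_m(a)=\sum_{\substack{m\mid\det(s,s')\\a(s,s')=a}}g_1(s)g_2(s'),\\
\cT_l(m)=\sumst_{a,k\ (m)}\lambda_m(a)\,\widehat\alpha_1(-ak/m)\,\widehat\alpha_2(k/m).
\end{gather*}
Since $\Phi$ vanishes for $|d|\le D/P$, we are free to include or omit those pairs. For $m\le M$ we include all of them, and for $m>M$ we omit them. To prove \eqref{eq:goal}, it is enough to show that
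\begin{equation}\label{eq:goal2}
\sum_l\mu(l)\sum_{m\ll D}\cT_l(m)\ \ll\ D^2L^2P^CN^{-\kappa+\vep}.
\end{equation}

Write $\lambda(m,\chi)=\sum_a\lambda_m(a)\chi(a)$. Then
\begin{equation}\label{eq:Tchar}
\cT_l(m)=\frac1{\varphi(m)}\sum_{\chi\ (m)}\chi(-1)\lambda(m,\chi)
\sum_k\bar\chi(k)\widehat\alpha_1\Big(\frac km\Big)\sum_{k'}\chi(k')\widehat\alpha_2\Big(\frac{k'}m\Big).
\end{equation}
Any set of characters contributes at most $V(m)$ times the largest $|\lambda(m,\chi)|$ in that set, where $V(m)=\sum_{i}\sum_k^*|\widehat\alpha_i(k/m)|^2$. By orthogonality and the divisor bound,
\begin{equation}\label{eq:V}
\sum_{m\le M'}\frac{V(m)}m\ \ll\ \sum_{m\le M'}\ \sum_{n\equiv n'\,(m)}|\alpha(ln)\alpha(ln')|\ \ll\ M'L_l+N^\vep L_l^2.
\end{equation}

\smallskip
\emph{The moduli $m\le M$.} Let $\Sigma_i=\sum_sg_i(s)\ll D$. On $\ell^2(\Omega_m)$, summing over scalars against $\chi$ is $\varphi(m)$ times an orthogonal projection. So Corollary \ref{cor:equi}(a) gives
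\[
\lambda(m,\chi)=\bo_{\chi=1}\frac{\varphi(m)}{|\Omega_m|}\Sigma_1\Sigma_2+O\Big(P^CN^\vep\frac{D^2}m\Big(\frac DM\Big)^{-c_2}\Big).
\]
We have $(D/M)^{-c_2}=N^{-4\kappa}$ and $M/L\ll N^{3\kappa}$. By \eqref{eq:V} and \eqref{eq:Ll}, the error term is acceptable in \eqref{eq:goal2}. The main term contributes
\[
\Sigma_1\Sigma_2\sum_{n,n'}\alpha(n)\alpha(n')\,e\Big(\frac{\tau_1n+\tau_2n'}N\Big)\sum_{l\mid(n,n')}\mu(l)\sum_{m\le M}\frac{c_m(n/l)c_m(n'/l)}{|\Omega_m|}.
\]
Now $|\Omega_m|\asymp m^2$ and $|c_m(n)|\le\sum_{f\mid(m,n)}f$. So extending the sum to all $m$ costs
\[
\ll\ D^2\sum_l\sum_{m>M}\frac1{m^2}\Big(\sum_{f\mid m}fL_{lf}\Big)^2\ \ll\ \frac{D^2N^\vep}M\sum_{l,f}fL_{lf}^2\ \ll\ \frac{D^2N^{1+\vep}L}M,
\]
which is acceptable because $N/(ML)\ll N^{-\kappa}$.

The completed sum over $l$ and $m$ is an Euler product. Its factor at $p$ is
\[
\frac{p^2}{p^2-1},\qquad\frac p{p+1},\qquad\text{or}\qquad\frac{p-1}{p+1},
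\]
according as $p$ divides neither, one, or both of $n$ and $n'$. It therefore equals $\zeta(2)\varphi(n)\varphi(n')/(nn')$. By \eqref{eq:bal}, the main term is $\ll D^2L^2P^CN^{-2\kappa}$.

\smallskip
\emph{The good moduli $m>M$.} Here $\lambda(m,\chi)=\sum_dK(d,\chi)$, summed over multiples $d$ of $m$ with $|d|\ge D/P$. By \eqref{eq:Fd},
\begin{equation}\label{eq:lam}
\lambda_m(a)\ \ll\ P^4(D/m)^2.
\end{equation}
Fix $l$, and call $m$ \emph{good} if
\[
\sum_{\substack{m\mid d\\|d|\ge D/P}}K^*(d)\le\frac{D^{2-c_1/2}}m
\qquad\text{and}\qquad
\sum_n|\alpha(ln)|\,(n,m)\le D^{1/10}L_l.
\]
Let $\cM$ be the set of the remaining $m$ with $M<m\ll D$. Apply Proposition \ref{prop:char} with $P^3$ in place of $P$, and use $\sum_{m\ll D}(n,m)\ll DN^\vep$. Markov's inequality then gives
\[
|\cM|\ \ll\ D^{1-c_1/3}.
\]

For good $m$, the characters of conductor at least $D^{1/100}$ contribute, by \eqref{eq:V} and \eqref{eq:Ll}, a total of
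\[
\ll\ D^{2-c_1/2}\sum_l(DL_l+N^\vep L_l^2)\ \ll\ D^2L^2\,D^{-c_1/2}N^{(b_0+1)\kappa+\vep}.
\]
This is acceptable for small $\kappa$.

There are at most $D^{1/50}$ other characters modulo $m$. If $\chi$ has conductor $f$, then $\sum_k\chi(k)e(kn/m)\ll f^{1/2}(n,m)m^\vep$. So for these characters, the sums over $k$ and $k'$ in \eqref{eq:Tchar} are each $\ll D^{1/200+1/10+\vep}L_l$. By \eqref{eq:lam}, they contribute $\ll P^4D^{2+1/4}L^2/M$ in total, which is also acceptable.

\smallskip
\emph{The moduli in $\cM$.} Consider the reduced fractions with denominator in $\cM$. Call one \emph{crowded} if it is within $1/N$ of another, modulo $1$. For given $m,m'$, there are at most $2mm'/N$ pairs with $0<\|k/m-k'/m'\|<1/N$. So $O(|\cM|mD/N)$ fractions with denominator $m$ are crowded. The other fractions are $1/N$ apart, and by the large sieve the sum of $|\widehat\alpha_i|^2$ over all of them is $\ll NL_l$.

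Use \eqref{eq:lam}, and apply Cauchy--Schwarz to the two kinds of fractions separately. This gives
\begin{align*}
\sum_{m\in\cM}|\cT_l(m)|\ &\ll\ P^4\sum_i\sum_{m\in\cM}\frac{D^2}{m^2}\Big(\sumst_{k\ (m)}|\widehat\alpha_i(k/m)|\Big)^2\\
&\ll\ P^4D^2\Big(\frac{|\cM|D}N\sum_{m\in\cM}\frac{V(m)}m+\frac{NL_l}M\Big).
\end{align*}
By \eqref{eq:V} and \eqref{eq:Ll}, the sum of this over $l$ is
\[
\ll\ P^4D^2L^2N^\vep\big(D^{-c_1/3}N^{(3b_0+1)\kappa}+N^{-\kappa}\big).
\]
For small $\kappa$ the second term dominates. This proves \eqref{eq:goal2}, and with it the theorem.
\end{proof}

\subsection{The exceptional set}

It remains to build a sequence $\alpha$ from the exceptions.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Fix $\kappa$ as in Theorem \ref{thm:main}, and also small in terms of $c_0$. Take $A$ so large that $2-2\delta<\frac12\min(\kappa',c_0)$.

Let $Z(z)=\sum R(n)n^{-z}$. It is a classical consequence of the Ruelle--Perron--Frobenius theorem that $Z$ is meromorphic near the closed half-plane $\Re z\ge2\delta$, and that its only pole there is a simple one at $z=2\delta$, with residue $\mathfrak c$. See \cite{Hen90,Lal89}, and \cite{MOW19} for much more. By Proposition \ref{prop:gap} with $m=1$, $B=I$ and $x=0$, the function $Z$ is also holomorphic and $O(|z|^C)$ for $\Re z\ge2-c_0$, $|\Im z|\ge A^{C_1}$. By compactness, for some $\eta_1=\eta_1(A)\in(0,c_0/4)$ it has no other pole in $\Re z\ge2\delta-\eta_1$.

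Let $\psi_i(x)=\psi(xN^{\kappa-1}-i)$ be a smooth nonnegative partition of unity at scale $N^{1-\kappa}$. Apply Mellin inversion to a $\psi_i$ that meets $[N,2N]$. Move the contour to $\Re z=2\delta-\eta_1$ for $|\Im z|\le A^{C_1}$, and to $\Re z=2-c_0$ beyond that. We obtain
\[
\sum_n\psi_i(n)R(n)=\mathfrak c\int\psi_i(x)x^{2\delta-1}\,dx+O\big(N^{2\delta-\kappa-\eta_1}+N^{2-c_0+C\kappa}\big).
\]
Since $\sum_{n\le x}\varphi(n)/n=x/\zeta(2)+O(\log x)$, it follows that
\begin{equation}\label{eq:short}
\sum_n\psi_i(n)\big(R(n)-\fM(n)\big)\ \ll\ N^{2\delta-1-\eta_1}\sum_n\psi_i(n).
\end{equation}

Fix $0<\eta<\min(\kappa'/2,\kappa,\eta_1)$, and suppose that \eqref{eq:asym} fails for at least $2L$ integers in $[N,2N]$. Then there is a set $E$ of exactly $L$ of them on which $R-\fM$ has constant sign. Put
\[
\alpha=\bo_E-\sum_i\nu_i\psi_i,\qquad
\nu_i=\frac{\sum_{n\in E}\psi_i(n)\varphi(n)/n}{\sum_n\psi_i(n)\varphi(n)/n}\ \in\ [0,1].
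\]
Then $|\alpha|\le1$ and $\sum|\alpha(n)|\ll L$. Each function $(\bo_E-\nu_i)\psi_i$ has sum zero against $\varphi(n)/n$. Hence, for Lipschitz $f$,
\[
\sum_n\alpha(n)\frac{\varphi(n)}nf(n/N)\ \ll\ LN^{-\kappa}\operatorname{Lip}(f).
\]
This gives \eqref{eq:bal}, and also $\sum\alpha(n)\fM(n)\ll LN^{2\delta-1-\kappa}$. Theorem \ref{thm:main} and \eqref{eq:short} now yield
\[
\sum_{n\in E}\big(R(n)-\fM(n)\big)\ \ll\ LN^{2\delta-1}\big(N^{-\kappa'/2}+N^{-\kappa}+N^{-\eta_1}\big).
\]
But the left side has absolute value $\gg LN^{2\delta-1-\eta}/\log N$, a contradiction for large $N$. Summing over dyadic ranges completes the proof.
\end{proof}

\begin{thebibliography}{MOW19}

\bibitem[BD17]{BD17}
J.~Bourgain and S.~Dyatlov.
Fourier dimension and spectral gaps for hyperbolic surfaces.
\emph{Geom. Funct. Anal.}, 27:744--771, 2017.

\bibitem[BGS11]{BGS11}
J.~Bourgain, A.~Gamburd, and P.~Sarnak.
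Generalization of Selberg's $3/16$ theorem and affine sieve.
\emph{Acta Math.}, 207:255--290, 2011.

\bibitem[BK14]{BK14}
J.~Bourgain and A.~Kontorovich.
On Zaremba's conjecture.
\emph{Ann. of Math.}, 180:137--196, 2014.

\bibitem[BKM15]{BKM15}
J.~Bourgain, A.~Kontorovich, and M.~Magee.
Thermodynamic expansion to arbitrary moduli, 2015.
Appendix to \cite{MOW19}.

\bibitem[BSZ13]{BSZ13}
J.~Bourgain, P.~Sarnak, and T.~Ziegler.
Disjointness of M\"obius from horocycle flows.
In \emph{From Fourier analysis and number theory to Radon transforms and geometry}, pages 67--83. Springer, 2013.

\bibitem[Coh16]{Coh16}
P.~Cohen.
An analytic heuristic for multiplicity computation for Zaremba's conjecture, 2016.
Preprint, \texttt{arXiv:1608.08690}.

\bibitem[Dol98]{Dol98}
D.~Dolgopyat.
On decay of correlations in Anosov flows.
\emph{Ann. of Math.}, 147:357--390, 1998.

\bibitem[Hen90]{Hen90}
D.~Hensley.
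The distribution of badly approximable rationals and continuants with bounded digits, II.
\emph{J. Number Theory}, 34:293--334, 1990.

\bibitem[Hen92]{Hen92}
D.~Hensley.
Continued fraction Cantor sets, Hausdorff dimension, and functional analysis.
\emph{J. Number Theory}, 40:336--358, 1992.

\bibitem[Hen94]{Hen94}
D.~Hensley.
The distribution mod $n$ of fractions with bounded partial quotients.
\emph{Pacific J. Math.}, 166:43--54, 1994.

\bibitem[Hua15]{Hua15}
S.~Huang.
An improvement to Zaremba's conjecture.
\emph{Geom. Funct. Anal.}, 25:860--914, 2015.

\bibitem[IK04]{IK04}
H.~Iwaniec and E.~Kowalski.
\emph{Analytic number theory}.
Amer. Math. Soc., 2004.

\bibitem[K\'at86]{Kat86}
I.~K\'atai.
A remark on a theorem of H.~Daboussi.
\emph{Acta Math. Hungar.}, 47:223--225, 1986.

\bibitem[Lal89]{Lal89}
S.~Lalley.
Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits.
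\emph{Acta Math.}, 163:1--55, 1989.

\bibitem[MOW19]{MOW19}
M.~Magee, H.~Oh, and D.~Winter.
Uniform congruence counting for Schottky semigroups in $\SL_2(\Z)$.
\emph{J. Reine Angew. Math.}, 753:89--135, 2019.

\bibitem[Ran73]{Ran73}
G.~Raney.
On continued fractions and finite automata.
\emph{Math. Ann.}, 206:265--283, 1973.

\bibitem[RS24]{RS24}
J.~Rickards and K.~Stange.
Reciprocity obstructions in semigroup orbits in $\SL(2,\Z)$, 2024.
\texttt{arXiv:2401.01860}.

\bibitem[Sel65]{Sel65}
A.~Selberg.
On the estimation of Fourier coefficients of modular forms.
\emph{Proc. Sympos. Pure Math.}, 8:1--15, 1965.

\bibitem[Shk26]{Shk26}
I.~Shkredov.
On some results of Korobov and Larcher and Zaremba's conjecture, 2026.
Preprint, \texttt{arXiv:2603.14116}.

\bibitem[Zha26]{Zha26}
X.~Zhang.
Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture, 2026.
Preprint, \texttt{arXiv:2605.02518}.

\end{thebibliography}

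\end{document}
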